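# Tezuka's conjecture and fundamental classes of finite groups of Lie type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tezuka conjectured that a finite Chevalley group $G(q)$ and the free loop space $LBG$ have isomorphic mod $\ell$ cohomology rings when $q\equiv1\bmod\ell$ (mod 4 if $\ell=2$). We disprove this. The ring statement fails for $F_4$ and $E_8$, and for every $\ell$ and $q$ there is a reductive group for which even the Betti numbers differ. We also determine exactly which simply connected groups have a Grodal–Lahtinen fundamental class. It always exists, except in the presence of an $E_8$ factor when $\ell=3$ and $q\equiv4,7\bmod 9$.

## 1. Introduction

Fix a prime $\ell$. Cohomology has coefficients in $k=\mathbb F_\ell$ unless stated otherwise. Let $\mathbf G$ be a split connected reductive group over $\mathbb Z$, with compact form $G$ of dimension $d$. Put $G(q)=\mathbf G(\mathbb F_q)$ for a prime power $q$ prime to $\ell$.

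Let $\psi^q$ be the unstable Adams operation on $B=BG^\wedge_\ell$. By Quillen and Friedlander [F, Prop. 8.8, Thm. 12.2], $BG(q)$ is mod $\ell$ equivalent to
$$X_q=\{(b,\alpha): b\in B,\ \alpha\text{ a path from }b\text{ to }\psi^q b\}.$$
Grbić [G] used this description to compute the mod 2 cohomology of $G_2(q)$ and of its exotic analogue $\mathrm{Sol}(q)$. Her rings do not depend on $q$. Since $X_1=LB$, the following conjecture would explain this in general.

**Tezuka's conjecture** ([T]; see [K1, Conj. 1.4]). *If $\ell\mid q-1$, and $4\mid q-1$ when $\ell=2$, then $H^*(G(q))\cong H^*(LBG)$ as graded rings.*

### Previous results

The conjecture has been verified by calculation in various cases where $H^*(BG)$ is polynomial; see [KK, K2]. Kameko proved an additive isomorphism for spin groups [K2], and for any $G$ when $q$ is a sufficiently divisible power of a prime [K1].

The strongest results are due to Grodal and Lahtinen [GL]. A *fundamental class* for $G(q)$ is an element of $H^d(X_q)$ that restricts nontrivially to the fibre $\Omega B\simeq G^\wedge_\ell$ of $X_q\to B$. They prove the following.

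**(GL1)** For semisimple $G$, a fundamental class exists if and only if $H^*(G(q))$ is free of rank one over the string topology algebra of $BG$. In that case $H^*(G(q))\cong H^*(LBG)$ as $H^*(BG)$-modules, and the associated graded algebras of the Serre filtrations are isomorphic.

**(GL2)** For simply connected $G$ and $q\equiv1\bmod\ell$, a fundamental class exists, except possibly when $G$ has one of the factors
$$E_6,E_7,E_8\ \ (\ell=2),\qquad F_4,E_6,E_7,E_8\ \ (\ell=3),\qquad E_8\ \ (\ell=5).$$
The exceptions at $2$ disappear if $E_6(3)$, $E_6(5)$, $E_7(5)$ and $E_8(5)$ have fundamental classes.

They know no example with $q\equiv1\bmod \ell$ and no fundamental class, and they ask whether one always exists.

### New results

**Theorem A.** *Let $G$ be simply connected and $q\equiv1\bmod\ell$. Then $G(q)$ has no fundamental class if and only if $\ell=3$, $G$ has a factor $E_8$, and $q\not\equiv1\bmod9$.*

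This settles all eight open cases. Outside the one exception, all the conclusions of (GL1) hold.

**Theorem B.** *Let $q$ satisfy Tezuka's hypothesis, and let $m$ be the $\ell$-part of $q-1$.*

1. *If $(G,\ell)$ is $(F_4,3)$ or $(E_8,5)$ and $m=\ell$, then $H^*(G(q))$ and $H^*(LBG)$ are not isomorphic as graded rings.*
2. *Let $\mathbf G=SL_n/\mu_\ell$ with $n=\ell^2m$, and let $\hat{\mathbf G}=(\mathbf G\times\mathbb G_m)/\mu_\ell$ be the central product. For at least one of $\mathbf G$ and $\hat{\mathbf G}$, the finite group and the free loop space have different mod $\ell$ Betti numbers.*
3. *For $\mathbf G$ as in (2), $G(q)$ has no fundamental class. If $q=q_0^\ell$ with $q_0\equiv1\bmod\ell^2$, then $\psi^q$ nevertheless acts trivially on $H^*(BG)$.*

**Theorem C.** *For each $\mathbf G$ and $\ell$ there is an $e$ such that, whenever $q\equiv1\bmod\ell^e$, $H^*(G(q))\cong H^*(LBG)$ as algebras over the Steenrod algebra.*

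By Theorem B(2), $e$ cannot be independent of $\mathbf G$. We do not determine the least $e$, nor whether the Betti numbers differ in the exceptional case of Theorem A.

Our method is to show that a fundamental class exists exactly when a certain manifold $G/\Gamma$, with $\Gamma$ finite, is nonzero in $H_d(\Gamma)$. This can be decided without knowing $H^*(BG)$. The idea of comparing $X_q$ with $LB$ after pulling back to a finite subgroup appears in [K1, K2].

## 2. Essential subgroups

Let $K\le H$ be compact Lie groups and $n=\dim H/K$. Call $K$ **essential** in $H$ if some $u\in H^n(BK)$ satisfies $\int_{H/K}u\ne0$. Here coefficients are twisted by the orientation character of $\mathfrak h/\mathfrak k$; there is no twist when $\pi_0K$ is an $\ell$-group. The name follows Gromov's essential manifolds.

**Lemma 2.1.**

* (a) Let $K\le H\le G$. If $K$ is essential in $H$ and $H$ in $G$, then $K$ is essential in $G$. If $K$ is essential in $G$, so is $H$.
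* (b) If $\ell\nmid\chi(H/K)$, then $K$ is essential in $H$.
* (c) Preimages of essential subgroups under surjections are essential.
* (d) A surjection whose kernel has finite order prime to $\ell$ takes essential finite $\ell$-subgroups to essential subgroups.

*Proof.* For (a), integrate along the fibres of $BK\to BH$. For (b), use the Euler class of $\mathfrak h/\mathfrak k$. In (c) the homogeneous space is unchanged. In (d) it changes by a covering of degree prime to $\ell$, and the subgroup maps isomorphically to its image. ∎

For connected $K\le H$ of equal rank and $f\in H^n(BK;\mathbb Z)$, we use the standard formula
$$\int_{H/K}f=\pm\sum_{g\in W_H/W_K}g\Big(f\Big/\prod\alpha\Big),\tag{1}$$
where $\alpha$ runs over the positive roots of $H$ that are not roots of $K$. The sum is constant, so it may be evaluated at any regular point of the Cartan subalgebra.

Let $A$ be a finite $\ell$-group. Call an $r$-dimensional $kA$-module $V$ **good** if some class in $H^r(V\rtimes A)$ is nonzero on the Pontryagin product of a basis of $V$. If $A$ acts on a torus $T$, then the $\ell$-torsion subgroup $T[\ell]$ is good exactly when $T[\ell]\rtimes A$ is essential in $T\rtimes A$.

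**Lemma 2.2.** *Modules of dimension less than $\ell$ are good. Direct sums of good modules, and modules induced from good modules, are good. If $|A|=\ell$, then $T[\ell]$ is good for every torus $T$ with an $A$-action.*

*Proof.* Let $\tau\in H^1(V\rtimes A;V)$ be the class of the projection to $V$. Its $r$th power in $H^r(V\rtimes A;\Lambda^rV)$ takes the value $\pm r!$ on the product of a basis, and $\Lambda^rV\cong k$. This proves the first claim. For direct sums use cup products, and for induction use the Evens norm [E]. Finally, every $\mathbb Z_\ell[C_\ell]$-lattice is a sum of copies of $\mathbb Z_\ell$, $\mathbb Z_\ell[\zeta_\ell]$ and $\mathbb Z_\ell[C_\ell]$. ∎

**Lemma 2.3.** *Let $\Gamma$ be an essential finite $\ell$-subgroup of $H$. Let $E\le H$ be an elementary abelian $\ell$-subgroup, and put $C=C_H(E)$.*

* (a) *Some conjugate $\Gamma'$ of $\Gamma$ contains $E$ and has $\Gamma'\cap C$ essential in $C$.*
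* (b) *If $C$ is finite, every $u\in H^{\dim H}(\Gamma)$ with $\int_{H/\Gamma}u\neq0$ is non-nilpotent.*

*Proof.* The fixed set $(H/\Gamma)^E$ is a finite union of orbits $O=C/\Delta$, where $\Delta=\Gamma'\cap C$ for a conjugate $\Gamma'\supseteq E$. Let $\mathcal R$ be $H^*(E)$ with the Euler classes of nontrivial characters inverted. The localization formula [AP] gives
$$0\ne\int_{H/\Gamma}u=\sum_O\int_O \frac{u|_O}{e(\nu_O)}\quad\text{in }\mathcal R,$$
where $\nu_O$ is the normal bundle. If $C$ is finite and $u$ is nilpotent, the right side is nilpotent. This proves (b).

Both $u|_O$ and $e(\nu_O)$ are $C$-equivariant classes. They are therefore pulled back along $BE\times O\to BE\times B\Delta\to B\Delta$, where the second map is multiplication. So they lie in $\mathcal R\otimes I_O$, where $I_O$ is the image of $H^*(\Delta)\to H^*(O)$. The same holds for $e(\nu_O)^{-1}$, by a finite geometric series. Hence $\int_O$ is nonzero on $I_O$ for some $O$, which is (a). ∎

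## 3. A criterion for fundamental classes

Let $T\le G$ be the standard maximal torus and $W$ the Weyl group. Let $\widetilde W$ be the Tits group, that is, the group of integral points of the torus normalizer. For a power $m$ of $\ell$, put
$$N[m]=T[m]\cdot\widetilde W\subset G\cap\mathbf G(\mathbb Z[\mu_m]).$$

Suppose $m\mid q-1$. Then any $\ell$-subgroup $\Gamma\le N[m]$ embeds in $G(q)$ by reduction. Friedlander's comparison is constructed over the Witt vectors of $\overline{\mathbb F}_q$ and is natural for homomorphisms of group schemes. Thus $B\Gamma\to BG(q)\to X_q\to B$ is homotopic to the map $j$ induced by $\Gamma\subset G$. In particular $\psi^qj\simeq j$.

Identify $LBG$ with the Borel construction of the conjugation action on $G$. Let $\iota:BG\to LBG$ be the inclusion of the constant loops, and let $\delta=\iota_!(1)\in H^d(LBG)$ be the equivariant Poincaré dual of $1\in G$. Then $\delta$ restricts to a generator of $H^d(G)$, and
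$$\delta x=\iota_!\iota^*x,\qquad \iota^*\delta=e(\mathfrak g).\tag{2}$$

**Proposition 3.1.**

* (a) *If $m\mid q-1$ and $N[m]$ is essential in $G$, then $G(q)$ has a fundamental class.*
* (b) *Let $m>2$ be the $\ell$-part of $q-1$, and let $\Gamma$ be a Sylow $\ell$-subgroup of $N[m]$. Every fundamental class $\omega$ satisfies $\int_{G/\Gamma}\omega|_\Gamma\ne0$. In particular, if one exists then $\Gamma$ is essential.*

*Proof.* In both parts let $\Gamma$ be a Sylow $\ell$-subgroup of $N[m]$, and let $F_\Gamma$ be the homotopy fibre of $j$. Since $B$ is simply connected, the Eilenberg–Moore spectral sequence gives $H^*(F_\Gamma)\cong H^*(G/\Gamma)$.

(a) By Lemma 2.1, $\Gamma$ is essential. Choose $u\in H^d(\Gamma)$ with integral $1$. The homotopy $\psi^qj\simeq j$ identifies $j^*X_q$ with $j^*LB$ over $B\Gamma$, so $\delta$ defines a class on $j^*X_q$. Integrate $u\delta$ along the fibre $F_\Gamma$ of $j^*X_q\to X_q$. Over $\Omega B\subset X_q$ this fibration is $F_\Gamma\times\Omega B\to\Omega B$, and $u$ is the top class of the first factor. So the integral restricts to a generator of $H^d(\Omega B)$.

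(b) The order formula gives $|G(q)|_\ell=m^{\operatorname{rk}G}|W|_\ell$, so $\Gamma$ is a Sylow subgroup of $G(q)$. The homotopy fibre $F$ of $BG(q)\to B$ has the cohomology of $\Omega B$, so $\omega|_F\ne0$. The covering $F_\Gamma\to F$ has degree prime to $\ell$, so it is injective in cohomology. ∎

## 4. The obstruction for $E_8$

**Proposition 4.1.** *If $\ell=3$ and $q\equiv4,7\bmod9$, then $E_8(q)$ has no fundamental class.*

*Proof.* Suppose it has one. Then a Sylow 3-subgroup $\Gamma$ of $N[3]$ is essential in $G=E_8$.

There is an element $z\in T$ of order 3 with centralizer $SU(9)/\mu_3$, in which $z$ is the scalar $\zeta_9$. Index the nine coordinates by $A=(\mathbb Z/3)^2$, and let $A$ act by translations. Let $E$ be generated by $z$ and the diagonal matrices given by the characters of $A$. An element of $SU(9)$ that commutes with these matrices up to scalars permutes the coordinate lines by a translation. Hence
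$$C=C_G(E)=T\rtimes A.$$

By Lemma 2.3(a), $C$ has an essential subgroup $\Delta$ contained in a conjugate of $\Gamma$. Apply the same lemma inside $C$ to the elementary abelian subgroups $T[3]$ and $A$. After conjugating in $C$, we get $\Delta=D\rtimes A$ with $T[3]\le D\le T$.

We claim that $D=T[3]$. Since $D$ is conjugate into $\Gamma$, the map $BD\to B$ is fixed by $\psi^q$ up to homotopy. By Dwyer–Zabrodsky [DZ], homomorphisms from a finite $\ell$-group that induce homotopic maps to $B$ are conjugate. So $t\mapsto t^q$ on $D$ is induced by an element of $G$. This element centralizes $T[3]$, whose centralizer is $T$. Thus $t^q=t$ on $D$, proving the claim.

For $t\in T[3]$, choose a lift $\tilde t\in SU(9)$ and put $y(t)=\tilde t^{\,3}\in\mu_3$. This is a well-defined $A$-invariant homomorphism, so it extends to $\Delta$. Since $y(z)\ne1$ and $z$ is central,
$$\Delta=\langle z\rangle\times\Delta_1,\qquad\Delta_1=\ker y.$$

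Regard $y$ as a class in $H^1(\Delta)$. Choose $u\in H^8(\Delta)$ with nonzero integral over the 8-torus $C/\Delta=T/T[3]$. By the Künneth formula,
$$u=u_0+y\,u_1+(\beta y)\,u_2,\qquad u_0\in H^8(\Delta_1).$$
Bocksteins vanish on a torus. The map from our torus to $B\Delta_1$ factors through $B(\mathbb Z/3)^7$, so $u_0$ vanishes on it too. Thus the nilpotent class $yu_1$ has nonzero integral.

But $A$ is transitive on the coordinates, so $C_C(A)$ is finite. This contradicts Lemma 2.3(b). ∎

## 5. Existence: proof of Theorem A

A product has a fundamental class if and only if each factor has one. By (GL2), Proposition 3.1 and Proposition 4.1, it remains to prove that $N[m]$ is essential in the following cases.

| $\ell$ | $G$ | $m$ | Section |
|---|---|---|---|
| 2 | $E_7,E_8$ | 4 | 5.1 |
| 3 | $E_8$ | 9 | 5.1 |
| 3 | $F_4$ | 3 | 5.2 |
| 5 | $E_8$ | 5 | 5.2 |
| 3 | $E_6,E_7$ | 3 | 5.3 |
| 2 | $E_6$ | 2 | 5.4 |

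It suffices to find an essential subgroup of $G$ inside $N[m]$. We use Lemma 2.1 freely. For odd $\ell$, we lift $\ell$-subgroups of $W$ isomorphically to $\widetilde W$.

### 5.1. $E_7$ and $E_8$ at 2, and $E_8$ at 3

Let $\ell=2$ and $G=E_r$ with $r=7$ or $8$. Choose a subsystem $\Psi$ of type $A_1^r$. Its stabilizer $W_1$ has odd index in $W$, namely $135$ or $2025$. So $T\widetilde W_1$ is essential.

Put $D=\{t\in T:\alpha(t)=\pm1\text{ for all }\alpha\in\Psi\}$. Twice any weight lies in $\mathbb Z\Psi$, so $D\le T[4]$. The group $D\widetilde W_1$ acts on the sum of the $r$ real lines $\mathbb R(e_\alpha-e_{-\alpha})$, $\pm\alpha\in\Psi$, where the $e_\alpha$ belong to a Chevalley basis. The top Stiefel–Whitney class of this representation has integral $1$ over $T/D\cong(U(1)/{\pm1})^r$. Thus $D\widetilde W_1\le N[4]$ is essential.

Now let $\ell=3$ and $G=E_8$. A Sylow 3-subgroup $A$ of $W$ stabilizes a subsystem $A_2^4$. The common kernel $Z\le T$ of its roots has exponent 3. The module $(T/Z)[3]$ is a sum of modules induced from two-dimensional ones, so it is good. Its preimage in $T$ lies in $T[9]$. Hence $T[9]\rtimes A$ is essential in $T\rtimes A$, and so in $G$.

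### 5.2. $F_4$ at 3 and $E_8$ at 5

In both cases there is an element $z$ of order $\ell$ with centralizer
$$H=(SU(\ell)\times SU(\ell))/\langle(\zeta^c,\zeta)\rangle,\qquad \zeta=\zeta_\ell,\quad \ell\nmid c.$$
Its centre is $\langle z\rangle$. It is essential, since $\chi(G/H)$ is $32$ or $48384$. Let $x_i$ and $y_i$ be the standard weights of the two factors, and let $s_1,s_2$ be their cyclic permutation matrices.

The element $s_1s_2$ freely permutes the characters $x_i-cy_j$ with $i\ne j$. These are therefore the weights of a representation of $K=T\rtimes\langle s_1s_2\rangle$. Evaluate (1) for its Euler class on $H/T$ at a generic point with $x_i=cy_i$ for all $i$. Only the diagonal of $\Sigma_\ell\times\Sigma_\ell$ contributes, and its terms are equal. The result is $\pm c^{\binom\ell2}\ell!$.

The integral over $H/K$ is therefore $\pm c^{\binom\ell2}(\ell-1)!$, so $K$ is essential. By Lemma 2.2, so is $T[\ell]\rtimes\langle s_1s_2\rangle\le N[\ell]$.

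### 5.3. $E_6$ and $E_7$ at 3

Take $H\subset F_4$ as above, with the long-root $SU(3)$ as first factor. We may take $c=1$. Write $T_4$ for its maximal torus and put
$$G_0=SU(3)\cdot T_4,\qquad\Gamma_0=T_4[3]\rtimes\langle s_1\rangle.$$

**Proposition 5.1.** *Some class in $H^{10}(\Gamma_0\rtimes\langle s_2\rangle)$ has nonzero integral over $G_0/\Gamma_0$.*

*Proof.* The characters $x_i-y_1$ and $y_2-y_1$ identify $G_0$ with $U(3)\times U(1)$. Put $S=H^*(BT_4)$ and $R=S^{\Sigma_3}=H^*(BG_0)$. Quillen's calculation for general linear groups [Q2] identifies the restriction $H^*(G_0(7))\to H^*(T_4[3])$ with the inclusion of algebras of differential forms $\Omega_R\subset\Omega_S$. Here $\mathrm d$ lowers cohomological degree by one.

Put $b=y_2-y_1$, $a=s_2b-b$ and $R_0=k[a,b]$. Define $p$ and $P$ by
$$\prod_i(t-x_i)=\prod_i(t-y_i)+p\,(t-y_1)+P.$$
Then $R=R_0[p,P]$, and $s_2$ acts by
$$a\mapsto a,\qquad b\mapsto b+a,\qquad p\mapsto p,\qquad P\mapsto P+pb.$$

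The torus is essential in $U(3)\times U(1)$, so $G_0(7)$ has a fundamental class by Lemma 2.2 and Proposition 3.1(a). Positive-degree elements of $R$ vanish on the fibre. Hence $\omega=\mathrm da\,\mathrm db\,\mathrm dp\,\mathrm dP$ is a fundamental class. It is $s_2$-invariant. By Proposition 3.1(b), it suffices to show that $\omega$ survives in
$$H^*(C_3;\Omega_R)\Longrightarrow H^*(G_0(7)\rtimes\langle s_2\rangle).\tag{3}$$
This spectral sequence maps to
$$H^*(C_3;\Omega_S)\Longrightarrow H^*(T_4[3]\rtimes\langle s_1s_2\rangle).\tag{4}$$

Give $a,b,p,P$ the weights $1,1,2,3$, and let $\mathrm d$ preserve weight. The transpose-inverse automorphism acts on (3) by $(-1)^{\text{weight}}$. The class $\omega$ has weight 7. A differential on $\omega$ therefore has coefficients of odd weight and degree at most 9, hence of weight 1, 3 or 5. So it suffices to prove:

* (i) The spectral sequence (4) collapses at $E_2$.
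* (ii) The map $\hat H^*(C_3;\Omega_R)\to\hat H^*(C_3;\Omega_S)$ is injective in weights 1, 3 and 5.

Write $\hat H(M)$ for the Tate cohomology $\hat H^*(C_3;M)$. The indecomposable $kC_3$-modules are $k$, $U=\langle a,b\rangle$ and $kC_3$. Since $U$ is isomorphic to the augmentation ideal, $\hat H(U)$ is free over $\hat H(k)$ on a class $\xi$ of degree 1. For the same reason, the Künneth formula over $\hat H(k)$ holds for all modules.

Let $\nu=b^3-a^2b$. Then $R_0=k[\nu]\otimes(k\oplus U\oplus\text{free})$, and the quadratic part of $R_0$ is free. So
$$\hat H(R_0)=\hat H(k)[\nu]\{1,\xi\},\qquad\xi^2=0.\tag{5}$$

*Proof of (i).* The element $s_1s_2$ fixes no nonzero vector in the lattice of $T_4$, which is therefore isomorphic to $\mathbb Z[\zeta_3]^2$. Thus $\Omega_S\cong\Omega_{R_0}\otimes\Omega_{R_0}$. Its Tate cohomology is generated over $\hat H(k)$ by the classes $\nu$, $\xi$, $\mathrm d\xi$ and $\mathrm da\,\mathrm db$ of the two factors. Each is a permanent cycle:

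* $\nu$ is the top Chern class of an induced representation.
* $\mathrm da\,\mathrm db$ extends by the construction in Lemma 2.2.
* $\mathrm d\xi\in E_2^{1,1}$ survives because the extension splits.
* $\xi\in E_2^{1,2}$ comes from the split extension $T_4\rtimes C_3$, whose spectral sequence is zero in row 1.

In positive filtration, $E_2$ embeds in its localization at the periodicity class, which is Tate cohomology. Induction on the page proves (i).

*Proof of (ii).* Grade $\Omega_R=\bigoplus_j\Omega_{(j)}$ by total degree in $p,P,\mathrm dp,\mathrm dP$. The action preserves this grading. In weights 1, 3 and 5, the only part with $j\ge2$ is
$$p^2Y\oplus p^2\mathrm dY\oplus p\,\mathrm dp\,Y\oplus p\,\mathrm dp\,\mathrm dY,\qquad Y=\langle P/p,\,b,\,a\rangle\cong kC_3 .$$
This is free, so only $j=0,1$ contribute to Tate cohomology.

Put $M=R_0p\oplus R_0P$ and $M'=M\otimes\Lambda(\mathrm dU)$. Then
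$$\Omega_{(0)}=R_0\otimes\Lambda(\mathrm dU),\qquad\Omega_{(1)}=M'\oplus\mathrm dM'\cong M'\oplus M'.$$
The connecting map of $0\to R_0p\to M\to R_0\to0$ is multiplication by $\pm\xi$. By (5), its kernel and cokernel have no $\nu$-torsion. Hence $\hat H(M)$ has none. By the Künneth formula, neither do $\hat H(\Omega_{(0)})$ and $\hat H(\Omega_{(1)})$.

Let $V=\prod_{i<j}(x_i-x_j)$ and $h=\prod_{i\ne j}(x_i-y_j)$. Define
$$\rho:S\to R,\qquad\rho(f)=V^{-1}\sum_{g\in\Sigma_3}\operatorname{sgn}(g)\,g(hf),$$
where $\Sigma_3$ permutes the $x_i$. This map is $R$-linear and $s_1s_2$-equivariant. The cubic $\rho(1)$ is alternating in the $y_i$, and setting $x=y$ shows that $\rho(1)=\pm\nu$.

After inverting the discriminant $V^2$, we have $\Omega_S=S\otimes_R\Omega_R$. Applying $\rho\otimes1$ shows that any element of the kernel in (ii) is killed by $\nu V^{2i}$ for some $i$. Since $V^2\equiv\nu^2\bmod(p,P)$, its component with least $j$ is killed by a power of $\nu$. So the element is zero. ∎

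Now let $G$ be $E_6$ or $E_7$. Let $G'$ be $E_6$ in the first case and the Levi subgroup $E_6\cdot U(1)$ in the second. It is essential, since $\chi(G/G')$ is $1$ or $56$. Use the standard inclusions $\mathrm{Spin}(8)\subset F_4\subset E_6$, and put $A=\langle s_1,s_2\rangle$.

Exactly three weights of the 27-dimensional representation of $G'$ vanish on $T_4$. The stabilizer of this triple in $W(E_6)$ is $W(F_4)$. Let $T\rtimes A$ act on the direct sum of the other 24 weight spaces and $\mathfrak{so}_8/\mathfrak t_4$. This representation has real dimension $72=\dim G'/T$.

Evaluate (1) for its Euler class at a generic point of $\mathfrak t_4$. Only $W(F_4)$ contributes. On $\mathfrak t_4$, the numerator and denominator are each, up to sign, the product of the positive long roots of $F_4$ and the squares of the positive short roots. So the integral over $G'/T$ is $\pm|W(F_4)|=\pm1152$. The integral over $G'/(T\rtimes A)$ is $\pm128$.

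Thus $T\rtimes A$ is essential, and so is its overgroup $K=(SU(3)\cdot T)\rtimes\langle s_2\rangle$. Let $T'$ be the identity component of $C_T(\mathrm{Spin}(8))$. The surjection
$$(G_0\times T')\rtimes\langle s_2\rangle\to K$$
has a 2-group as kernel. Multiply the class of Proposition 5.1 by the class for $T'[3]\rtimes\langle s_2\rangle$ given by Lemma 2.2. This shows that $(\Gamma_0\times T'[3])\rtimes\langle s_2\rangle$ is essential in the source. Its image $T[3]\rtimes A\le N[3]$ is therefore essential in $K$, and so in $G$.

### 5.4. $E_6$ at 2

We show that each group in the chain
$$E_6\supset\mathrm{Spin}(10)\cdot T\supset L\supset M\supset J\supset\Gamma$$
is essential in the preceding one. Here $L=\mathrm{Spin}(8)\cdot T$, the group $M\subset L$ is the maximal-rank subgroup with root system $A_1^4$, and $J,\Gamma$ are defined below. The first quotient has Euler characteristic 27.

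*The subgroup $L$.* The 16-dimensional representation of $\mathrm{Spin}(10)\cdot T$ has weights $t+\frac12\sum_{i=1}^5\epsilon_ix_i$, where $\epsilon_i=\pm1$ and $\prod\epsilon_i=1$. Those with $\epsilon_1=-1$ form a representation of $L$. Evaluate (1) for its Euler class at a generic point with
$$t+x_1/2=0,\qquad x_2+\dots+x_5=0.$$
The weights $(+++++)$ and $(+----)$ vanish there, which kills nine of the ten terms. In the remaining term, numerator and denominator are both $\pm\prod_{j>1}(x_1^2-x_j^2)$. So the integral is $\pm1$.

*The subgroup $M$.* The space $L/M$ is the Grassmannian of oriented 4-planes in $\mathbb R^8$. The Euler class $a$ of its tautological bundle has $\int a^4=\pm2$. In terms of the orthogonal roots, $a=(\alpha_1^2-\alpha_2^2)/4$.

A triality permuting $\alpha_1,\alpha_2,\alpha_3$ cyclically gives classes $a,b,c$ with sum zero. Hence
$$a^4+b^4+c^4=2(a^2b^2+b^2c^2+c^2a^2),$$
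and so $\int a^2b^2=\pm1$. The three 8-dimensional representations of $\mathrm{Spin}(8)$ extend to $L$. On $L/M$, the classes $a^2$ and $b^2$ are the top Chern classes of 4-dimensional $M$-summands of these. So $M$ is essential.

*The subgroup $J$.* Inside $SU(6)\cdot SU(2)\subset E_6$ we have
$$M=\big(S(U(2)^3)\times SU(2)\big)/{\pm1}.$$
Embed $J=S(O(2)^4)/{\pm1}$ by $(g_i)\mapsto(\lambda g_i)$, where $\lambda^2=\det g_4$. Let $V_i$ be the standard real representation of the $i$th factor $O(2)$. The surjection $M\to\bar M=U(2)^3/U(1)$ takes $J$ onto $\bar J=O(2)^3/{\pm1}$.

The space $\bar M/\bar J$ fibres over $PU(2)/PO(2)=\mathbb{RP}^2$ with fibre $(U(2)/O(2))^2$. Write $w_j=w_j(V_1)$ and $w_j'=w_j(V_i)$, for $i=2$ or $3$. Then
$$w_4(V_1\otimes V_i)=(w_2+w_2')^2+(w_1+w_1')(w_1w_2'+w_1'w_2).$$
Since $H^*(U(2)/O(2))=\Lambda(w_1',w_2')$, the integral of this class along $U(2)/O(2)$ is $w_1$. Therefore
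$$\int_{\bar M/\bar J}w_4(V_1\otimes V_2)\,w_4(V_1\otimes V_3)=\int_{\mathbb{RP}^2}w_1^2=1.$$
So the preimage $J'$ of $\bar J$ is essential in $M$.

The kernel of $M\to\bar M$ is $\mu_3\times SU(2)$, and it meets $J$ in $SO(2)$. Thus $J'/J$ consists of three copies of $SU(2)/SO(2)$. Regard $J$ as a subgroup of $PSO(8)$. The class in $H^2(BJ)$ of a half-spin double cover restricts to $w_2$ on $SO(2)$, so it has integral 1 on each copy. Hence $J$ is essential.

*The subgroup $\Gamma$.* Let $D_8\subset O(2)$ be the group of signed permutation matrices, and put $\Gamma=S(D_8^4)/{\pm1}$. The product of the four characters $D_8\to\Sigma_2$, viewed as classes of degree one, has integral 1 over $J/\Gamma=(O(2)/D_8)^4$.

Finally, $\Gamma$ is generated by elements of $T[2]$ and the Tits lifts of the four reflections. So $\Gamma\le N[2]$. This completes the proof of Theorem A. ∎

## 6. Counterexamples: proof of Theorem B

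### Part (1)

We show that the annihilator of $H^3$ contains a non-nilpotent element in $H^*(LBG)$, but not in $H^*(G(q))$. Keep the notation of §5.2.

*The loop space.* Let $g,h\in SU(\ell)$ be the clock and shift matrices. The subgroup $\langle z,(g^c,g),(h,h)\rangle$ of $H$ is elementary abelian and fixes no nonzero vector of $\mathfrak g$. So $e(\mathfrak g)$ is non-nilpotent, and by (2) so is $\delta$. Since $H^3(BG)=0$, (2) also gives $\delta\cdot H^3(LBG)=0$.

*The finite group.* Let $\kappa$ generate $H^4(B;\mathbb Z_\ell)$. Its image in $H^4(G(q);\mathbb Z_\ell)$ is killed by $q^2-1$, hence by $\ell$. So its reduction $\bar\kappa$ equals $\beta x$ for some $x\in H^3(G(q))$.

We claim that $\bar\kappa|_E\ne0$ for every maximal elementary abelian $\ell$-subgroup $E\le G(q)$. Granting this, $x|_E\neq0$. Any class annihilating $x$ then restricts to a zero divisor, hence to a nilpotent element, on every such $E$. By Quillen's theorem [Q1] that class is nilpotent, as required.

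To prove the claim, conjugate $E$ into the Sylow subgroup $T[\ell]\rtimes\langle s_1,s_2\rangle$. Let $\bar E$ be its image in $\langle s_1,s_2\rangle$. By maximality, $E$ contains $T[\ell]^{\bar E}$, and in particular $z$. As $\dim T[\ell]=2\ell-2>\ell$, this fixed space has dimension at least 2 when $\bar E$ is cyclic. So $E$ has rank at least 3 in every case.

The group $H^2(BH)$ is spanned by the class $\eta$ of the universal cover of $H$. Pull $\bar\kappa$ back along the multiplication $B\langle z\rangle\times BH\to BH$. Its component of bidegree $(2,2)$ is $v\otimes\eta$ for some $v\in H^2(\langle z\rangle)$. On $T$, the class $\kappa$ is the basic quadratic form on the coroot lattice, which is nondegenerate mod $\ell$. Hence $v\ne0$.

Suppose that $\bar\kappa|_E=0$. Then $\eta|_E=0$, so the preimage $\tilde E$ of $E$ in $SL_\ell\times SL_\ell$ is abelian. Work now over $\overline{\mathbb F}_q$. The group $\tilde E$ is diagonalizable and has connected centralizer.

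If some element centralized $E$ but not $\tilde E$, its commutators would define a nontrivial character $\chi$ of $E$. That element would cyclically permute $\ell$ eigenlines of $\tilde E$ in each factor. Then $\ker\chi$ would be central, so $E$ would have rank at most 2, which is impossible. Thus $C_{\mathbf H}(E)$ is connected.

By Lang's theorem, $E$ is conjugate in $H(q)$ into $T[\ell]$, and by maximality onto it. But $\bar\kappa|_{T[\ell]}\ne0$, a contradiction. ∎

### Parts (2) and (3)

The centre $Z$ of $G=SU(n)/\mu_\ell$ is cyclic of order $\ell m$. Write $n=\ell^a$. The $a$-fold tensor products of clock and shift matrices generate an elementary abelian subgroup $E\le G$ of rank $2a$. Its image in $PU(n)$ is self-centralizing, so $C_G(E)=EZ$ is a finite $\ell$-group. In particular $e(\mathfrak g)\ne0$.

*Proof of (2).* Identify $Z$ with $\mu_{\ell m}$, and form $\hat{\mathbf G}$ using the diagonal $\mu_\ell$. The map $[g,\lambda]\mapsto\lambda^\ell$ gives an exact sequence
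$$1\to\mathbf G\to\hat{\mathbf G}\to\mathbb G_m\to1.$$
The central subgroup $\{[\lambda,\lambda]:\lambda\in\mu_{\ell m}\}$ maps isomorphically onto $\mu_m$, so its points are $\mathbb F_q$-rational. The prime-to-$\ell$ part of $\mathbb F_q^\times$ lifts to the central $\mathbb G_m$. Hence $\hat G(q)\cong G(q)\times\mathbb F_q^\times$. Writing $b_i$ for mod $\ell$ Betti numbers, we obtain
$$b_d(\hat G(q))=\sum_{i\le d}b_i(G(q)).\tag{6}$$

Now consider the fibration $LBG\to LB\hat G\to LBU(1)\simeq S^1\times BU(1)$. Its monodromy is translation by a central element $z_0\in G$ of order $\ell$. This moves $\delta$ to the equivariant dual of a nonidentity central point. That class is killed by $\iota^*$, whereas $\iota^*\delta=e(\mathfrak g)\ne0$. So the monodromy on $H^d(LBG)$ is nontrivial, and the Serre spectral sequence gives
$$b_d(LB\hat G)<\sum_{i\le d}b_i(LBG).\tag{7}$$
By (6) and (7), the Betti numbers cannot agree for both $\mathbf G$ and $\hat{\mathbf G}$. ∎

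*Proof of (3).* A finite $\ell$-group has no proper essential subgroup. If $G(q)$ had a fundamental class, Proposition 3.1(b) and Lemma 2.3(a) would therefore put $EZ$ inside a conjugate of $N[m]$. Then $Z\le T[m]$, which is false.

For the last assertion, put $G_1=U(n)/\mu_\ell$. The $\ell$th power map sends its maximal torus $\Sigma_n$-equivariantly onto $U(1)^n$, and the preimage of $\mu_\ell^n$ has exponent $\ell^2$. Permutation modules are good, so $N[\ell^2]$ is essential in $G_1$. Thus $G_1(q_0)$ has a fundamental class.

Integration along the fibre now shows that $H^*(BG_1)\to H^*(G_1(q_0))$ is injective. So $\psi^{q_0}$ acts trivially on $H^*(BG_1)$. The Gysin sequence of the circle bundle $BG\to BG_1$ gives $((\psi^{q_0})^*-1)^2=0$ on $H^*(BG)$. Therefore $(\psi^q)^*=((\psi^{q_0})^*)^\ell=1$. ∎

## 7. Proof of Theorem C

**Step 1: some $G(q_0)$ has a fundamental class.** The Tits group splits $N_G(T)/T[2]$ as $\bar T\rtimes W$, where $\bar T=T/T[2]$. Let $\Lambda=\pi_1\bar T$, and let $A$ be a Sylow $\ell$-subgroup of $W$. The equivariant dual of $1\in\bar T$ is a class in $H^*(\Lambda\rtimes A)$ restricting to the top class of $\Lambda$. Comparison of Hochschild–Serre spectral sequences gives
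$$H^*(\Lambda\rtimes A)=\varinjlim_i H^*(\Lambda/\ell^i\rtimes A).$$
So $\bar T[\ell^i]\rtimes A$ is essential in $\bar T\rtimes A$ for large $i$. Hence $N[m]$ is essential for large $m$, and Proposition 3.1 applies.

Fix such a $q_0$, with $q_0\equiv1\bmod\ell^2$. Put $\sigma=\psi^{q_0}$ and $Z=X_{q_0}$. Choose $u\in H^d(Z)$ with fibre integral 1.

**Step 2: descent.** For any fibration $X\to B$, the diagram
$$H^*(X)\xrightarrow{p^*}H^*(X\times_BZ)\rightrightarrows H^*(X\times_BZ\times_BZ)\tag{8}$$
is an equalizer. Indeed $p_!(u\,p^*x)=x$, so $p^*$ is injective. If $p_1^*y=p_2^*y$, then
$$y=p_{1!}(p_2^*u\cdot p_1^*y)=p_{1!}p_2^*(uy)=p^*p_!(uy).$$

**Step 3: comparison.** Compose paths from right to left. For a path $h$ from $b$ to $\sigma b$, put $h_n=\sigma^{n-1}(h)\cdots\sigma(h)\,h$. The map $(\alpha,h)\mapsto(h_n^{-1}\alpha,h)$ is an equivalence
$$X_{q_0^n}\times_BZ\simeq LB\times_BZ.$$
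Under it, diagram (8) for $X_{q_0^n}$ becomes diagram (8) for $LB$, except that $p_2$ is precomposed with the self-map
$$\tau_n(\gamma,h,h')=((h_n')^{-1}h_n\gamma,\,h,\,h')$$
of $Y=LB\times_BZ\times_BZ$.

Define self-equivalences of $Y$ over $Z\times_BZ$ by
$$\Phi(\gamma)=(h')^{-1}\sigma(\gamma)h,\qquad\Psi(\gamma)=h^{-1}\sigma(\gamma)h.$$
Then $\Phi^n\simeq\tau_n\Psi^n$. The graded algebra $H^*(Y)$ is finite over $H^*(B)$, so it is finitely generated over the finite field $k$. Its automorphism group is therefore finite, of order $n_0$ say.

If $n_0\mid n$, then $\tau_n^*=1$, and the two equalizers coincide. Thus
$$H^*(G(q_0^n))\cong H^*(LBG)$$
as algebras over the Steenrod algebra.

Finally, by [BMO, Thm. A], the $\ell$-fusion system of $G(q)$ depends only on the closed subgroup of $\mathbb Z_\ell^\times$ generated by $q$. Hence so does $H^*(G(q))$ as an algebra over the Steenrod algebra. Every $q$ sufficiently close to 1 generates the same closed subgroup as some $q_0^{n_0\ell^i}$. ∎
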